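\documentclass[11pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\M}{\mathsf M}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\title{A non-trivial continuum limit for four-dimensional loop percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study two families of loop soups on $\Z^4$: the full soup of a spread-out walk of range $L\to\infty$, and the nearest-neighbor soup restricted to loops of diameter greater than $N\to\infty$. For every intensity $\alpha>2$ we prove that the rescaled clusters of both families converge to the same limit. This limit is a non-trivial random partition of the Brownian loop soup in $\R^4$, although the loops of that soup are pairwise disjoint. It is invariant under isometries but not under dilations, and it is asymptotically free: two loops of size $r\to0$ are connected with probability of order $1/\log(1/r)$. For large $\alpha$ it percolates. In the spread-out case the limit appears at the length
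\[
 \xi_L=\exp\Bigl\{(1+o(1))\frac{2\pi^2L^4}{9(\alpha-2)}\Bigr\}.
\]
For $\alpha<2$ all scaling limits of these families are trivial. The proof shows that every local change of the model acts at large distances as a change of a single coupling constant, up to a polynomially small error.
\end{abstract}
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction and main result}

Two Brownian loops in $\R^4$ never meet, and two nearby random-walk loops of diameter $r$ meet only with probability of order $1/\log r$. This suggests that clusters reduce to single loops in the scaling limit, leaving logarithms as the only trace of the interaction. We show that the outcome depends on the intensity.

Let $g(r)$ measure the chance that two loops of size $r$ are connected through smaller ones. As $r$ grows, contacts between the same two loops begin to overlap, which lowers $g$. At the same time new loops become available as bridges, which raises it. Both effects are quadratic, and to that order
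\begin{equation}\label{flow}
 \frac{dg}{d\log r}=\frac{\alpha-2}{2\pi^2}\,g^2 .
\end{equation}
For $\alpha>2$, an arbitrarily weak microscopic interaction therefore becomes macroscopic at some length $\xi$. Our aim is to prove that the clusters converge on that length, and that the limit forgets the microscopic model.

\subsection{The discrete loop soups}

Let $P$ be a symmetric step distribution on $\Z^4$. Give a rooted loop $(x_0,\dots,x_n=x_0)$, $n\ge2$, the mass $n^{-1}\prod_iP(x_i-x_{i-1})$, and forget the root. This defines the loop measure $\mu$, normalized as in \cite{CS,Vog}. The soup of intensity $\alpha$ is the Poisson process with intensity $\alpha\mu$. Its clusters are the classes generated by intersection of ranges. We consider two families.
\begin{itemize}
\item[(SO)] $P$ is uniform on $\{x:0<|x|_\infty\le L\}$, all loops are kept, and $L\to\infty$.
\item[(NN)] $P$ is the simple random walk step, only loops of diameter greater than $N$ are kept, and $N\to\infty$.
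\end{itemize}
Write $\alpha_c$ for the percolation threshold of a member of either family. Balls and diameters are Euclidean, and $B_r=B(0,r)$.

Let $D\subset\R^4$ be bounded and open with smooth boundary. The \emph{picture in $D$ at length $\xi$} is obtained as follows. Shrink the soup by the factor $\xi$, keep the loops contained in $D$, and record their ranges together with their partition into clusters of loops in $D$. Convergence of pictures means that, for every $\delta>0$, the loops of diameter greater than $\delta$ converge in law in the Hausdorff metric, jointly with their partition.

\subsection{The theorem}

\begin{theorem}\label{main}
Let $\alpha>2$. There are lengths $\xi_L$ and $\xi_N$ such that, for every $D$, the pictures of \textup{(SO)} at length $\xi_L$ and of \textup{(NN)} at length $\xi_N$ converge to the same law $\Pi_D$. Under $\Pi_D$ the loops form a Brownian loop soup of intensity $\alpha$ in $D$. Moreover:
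\begin{enumerate}
\item[(i)] The family $\Pi=(\Pi_D)$ is invariant under the isometries of $\R^4$.
\item[(ii)] The $\Pi_{B_r}$-probability that some class contains two loops of diameter greater than $r/4$ is comparable to $1/\log(1/r)$ as $r\downarrow0$. In particular the partition is non-trivial, and no dilation of ratio other than one preserves $\Pi$.
\item[(iii)] As $L\to\infty$, $\ \log\xi_L\sim 2\pi^2L^4/(9(\alpha-2))$.
\item[(iv)] There is an absolute constant $\alpha_1<\infty$ such that $\Pi$ percolates when $\alpha\ge\alpha_1$: for some $r>0$,
\[
 \liminf_{R\to\infty}\Pi_{B_R}(\text{some class meets both $B_r$ and $B_{R/2}^c$})>0 .
\]
\end{enumerate}
\end{theorem}

The same argument shows that the value two cannot be lowered.

\begin{theorem}\label{second}
Let $\alpha<2$. For any lengths with $\xi/L\to\infty$, respectively $\xi/N\to\infty$, the pictures converge to the Brownian loop soup partitioned into single loops. In both families, $2\le\liminf\alpha_c\le\limsup\alpha_c\le\alpha_1$.
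\end{theorem}

We do not treat $\alpha=2$, or the nearest-neighbor soup with all its loops, whose interaction is not weak. We also leave open the large-scale behavior of $\Pi$ for $2<\alpha<\alpha_1$, exponential decay of its bounded classes, and whether its partition is determined by its loops.

\subsection{Relation to earlier work and the role of dimension four}

Loop percolation on graphs goes back to Le Jan and Lemaire~\cite{LJL}. Chang and Sapozhnikov~\cite{CS} found that the one-arm probability on $\Z^4$ exceeds $R^{-2}$ by at least a power of $\log R$. Vogel~\cite{Vog}, using estimates of Gao~\cite{Gao}, proved a polylogarithmic upper bound at small intensity. That paper is our starting point. It identifies the screening of overlapping contacts as the effect that keeps loop chains summable. Equation~\eqref{flow} gives the exact strength of this screening, and we work at the intensities where it is overcome. No estimate from these papers is used below.

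In the plane, Brownian loops intersect, and their clusters describe the lattice limit \cite{SW,Lupu}. Werner~\cite{Wer} asked whether microscopic loops can glue the disjoint Brownian loops of $\R^4$ and $\R^5$ into non-trivial clusters. Cai and Ding~\cite{CD} answered this for the critical metric-graph soup at $\alpha=1/2$, whose clusters are the sign clusters of the Gaussian free field. Their limit is conformally invariant. Theorem~\ref{main} gives a different kind of gluing. It exists on a half-line of intensities, uses no Gaussian field, and carries a length scale.

The closest analogues are continuum limits at a marginally relevant coupling. Examples are the critical two-dimensional stochastic heat flow of Caravenna, Sun and Zygouras~\cite{CSZ} and the negative-coupling $\varphi^4_4$ model of Gaw\k{e}dzki and Kupiainen~\cite{GK}. By contrast, the usual four-dimensional Ising and $\varphi^4$ models have Gaussian limits~\cite{ADC}. At $\alpha=0$, equation~\eqref{flow} is the flow for random-walk intersections studied in \cite{Aiz,FF}. We found its general form from the one-loop flow of $q\to1$ coupled $O(2\alpha)$ fields, but that heuristic plays no part in the proof.

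Several ideas in the proof are borrowed. Convergence through a Cauchy property, without a prior description of the limit, is the strategy of \cite{Koz,CSZ,CD}. Trading one Russo derivative for another comes from Aizenman and Grimmett~\cite{AG}. Proposition~\ref{rank} is a weak-coupling version of the ratio limits of Garban, Pete and Schramm~\cite{GPS}. Its separation of one marginal direction from contracting ones follows the renormalization group, as in \cite{BBS}.

\subsection{Structure of the argument}

We enlarge the class of models by allowing random links between nearby points of loops. A \emph{standard model} has no loops of diameter up to $s$, and has links of range $s$ and strength $g$. We define a running coupling $v(r)$, and $\xi$ is the first scale at which it exceeds a small constant.

First, Section~\ref{sec:sources} shows that a local perturbation, seen from a distance at which $v$ is still small, is almost a multiple of a single link between two passing loops. Second, Section~\ref{sec:cutoff} uses this to remove small loops continuously while adding links at the compensating rate. The lattice model is thereby replaced by a standard model with $s=\delta\xi$, at the cost of an error $O(\delta^{1/4})$. Third, Section~\ref{sec:flow} derives \eqref{flow} from a second-order computation in the standard model. Finally, standard models converge for fixed $\delta$ and are ordered by $g$. Section~\ref{sec:limit} deduces that all subsequential limits are dilates of one another.

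\paragraph{Constants and notation.}
Constants $c,C$ may depend on $\alpha$, but never on $L$, $N$, a radius, or the small parameters $\epsilon,\epsilon_0$. In Section~\ref{sec:sources} they are also independent of the scale ratio $K$, unless written $C_K$. The order of choices is $K$, then $\epsilon_0$, and then $L$ or $N$.

\section{Random-walk and loop-soup inputs}

\subsection{Random-walk estimates}

Let $\sigma^2$ be the variance of one coordinate of a step. From now on we divide space by $\sigma$. The walk lives on $\X=\sigma^{-1}\Z^4$, has identity covariance, and makes steps of length at most four. Densities refer to the measure $dx$, which is $\sigma^{-4}$ times counting measure. A \emph{visit} is a time point of a path, together with its position. Let $G$ be the density of visits at positive times, and put $b=1/(2\pi^2)$. Then $G(x)\le C(1+|x|)^{-2}$ and, for $1\le s\le r$,
\begin{equation}\label{green}
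 G(x)=b|x|^{-2}+O(|x|^{-3}),\qquad
 \int_{s<|x|<r}G^2\,dx=b\log(r/s)+O(1).
\end{equation}
For simple random walk see \cite[Chapter~4]{LL}. For (SO) the constants are uniform in large $L$. Indeed, in these units $\hat P(k)=1-|k|^2/2+O(|k|^4)$, $|\hat P|\le1-c$ away from the origin, and $\int|\hat P|^2\le C$. Fourier inversion gives the local limit theorem with error $O(n^{-3})$. Use it for $n\ge|x|^{3/2}$, and use Hoeffding's inequality for smaller $n$.

If $h\ge0$ is harmonic in $B_{2\rho}$ and $\rho\ge C$, then
\begin{equation}\label{harnack}
 h(x)\asymp h(0),\qquad h(x)=h(0)\bigl(1+O((1+|x|)/\rho)\bigr),\qquad x\in B_\rho .
\end{equation}
This follows from \eqref{green} by writing $h$, on a small ball, as the Green potential of a positive measure on its boundary, and then chaining balls; compare \cite[Section~6.3]{LL}.

We use the following standard facts about $\mu$. The density of several visits in a given cyclic order is the product of the Green functions of the arcs between them. Loops of diameter greater than $t$ have density of visits at most $C(1+t)^{-2}$, and those meeting $B_t$ have mass at most $C$. After diffusive rescaling, the macroscopic loops in a bounded domain converge, with their parametrizations, to the Brownian loop soup \cite{LTF,SS}. For (SO) this follows from the local limit theorem and tightness of bridges.

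\subsection{Windows}

A \emph{strand} is a loop, or a walk started far away. Consider a strand not contained in $B_{2r}$. An \emph{$r$-window} is a portion that starts at the first visit to $B_r$ after a visit outside $B_{2r}$, and ends at the next exit from $B_{2r}$. Windows around other centers are defined by translation.

Given the arcs between the windows, the windows are independent walks conditioned on their exit points. For loops this is seen by rooting at a uniformly chosen window: a loop with $j$ windows then has weight $j^{-1}\prod P$, which factorizes. The \emph{passage} of a window through a smaller concentric ball is its portion from the first to the last visit to that ball.

\begin{lemma}\label{window}
There is a constant $\kappa\ge4$ with the following property. Let $r\ge C$ and $\rho\ge\kappa r$. A $\rho$-window with arbitrary endpoints visits $B_r$ with probability comparable to $(r/\rho)^2$, and has density of visits comparable to $\rho^{-2}$ on $B_{\rho/2}$. Conditionally on visiting $B_r$, the laws of the passage for two choices of endpoints have density ratio $1+O((r/\rho)^{1/2})$, and this ratio lies in $[1/2,2]$.
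\end{lemma}

\begin{proof}
Let the endpoints be $a,z$, and let $H(\cdot,z)$ be the probability of leaving $B=B_{2\rho}$ at $z$. The window is the $H$-transform of the walk, and $H(\cdot,z)\asymp H(a,z)$ on $B_\rho$. With \eqref{green}, this gives the first two claims.

A passage $\gamma$ from $x$ to $y$ has probability $F(x)P(\gamma)F'(y)/H(a,z)$. Here $F(x)$ and $F'(y)$ are the total weights of the paths from $x$ to $a$, and from $y$ to the exit point $z$, that stay in $B$ and do not return to $B_r$. Stop these paths on leaving $B_t$, where $t=\sqrt{r\rho}$. From there on, avoiding $B_r$ costs a factor $1-O(r/\rho)$. Applying \eqref{harnack} to the killed Green function $G_B(\cdot,a)$ and to $H(\cdot,z)$ gives
\[
 F(x)=\sigma^{-4}e(x)G_B(0,a)(1+O(t/\rho)),\qquad F'(y)=e(y)H(0,z)(1+O(t/\rho)),
\]
where $e$ is the probability of leaving $B_t$ before returning to $B_r$. Up to these errors, the endpoints enter only through a constant factor.
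\end{proof}

A walk outside $B_{2r}$ returns to $B_r$ with probability at most $1/2$. Together with \eqref{harnack}, this shows that the number of $r$-windows in one larger window has a geometric tail. Likewise, the loops with $j$ windows have mass at most $C2^{-j}$. Let $k_r$ be the total number of $r$-windows, and condition on the endpoints of $k$ windows of radius $\rho\ge10r$. Then
\begin{equation}\label{moments}
 \E(1+k_r)^p\le C_p\bigl(1+k(r/\rho)^2\bigr)^p .
\end{equation}
If we also condition on which of them visit $B_{4r}$, and $n$ do, the bound is $C_p(1+n)^p$.

We fix a constant $s_0$ so large that all the above estimates apply to radii at least $s_0/(5\kappa)$.

\section{Linked soups and the running coupling}

\subsection{Models}

A \emph{model at scale $s\ge s_0$} consists of a weight $w$ and a link function $J$. The weight is a function of the diameter of a loop, with values in $[0,\alpha]$. It equals $\alpha$ above $s$ and, unless $s=s_0$, vanishes up to $s/2$. The function $J:\X\to[0,1]$ is symmetric, supported in $B_s$, and satisfies $\int J\le C$.

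Sample a soup with intensity $w\mu$. Link each pair of visits, at positions $x$ and $y$, independently with probability $J(x-y)$. A \emph{chain} is a sequence of distinct strands in which consecutive members are linked. Two visits are \emph{joined through} a set of loops if they are linked directly or by a chain of those loops.

Let $\phi_s$ be the uniform probability density on $B_s$. The \emph{standard model} $\M(s,g)$ has $w=\alpha\one\{\text{diameter}>s\}$ and $J=g\phi_s$.

The families (SO) and (NN) have $J=\one_{\{0\}}$, at scale $s_1=s_0$ and $s_1=2N$ respectively. We add a third family:
\begin{itemize}
\item[(ST)] any sequence of standard models $\M(s_1,g_1)$ with $g_1\to0$.
\end{itemize}
These three are the \emph{initial families}. We always write $g_1=\int J$, so that $g_1=\sigma^{-4}$ in (SO).

Let $W,W'$ be independent walks started at the lattice points nearest to $\pm3\kappa re_1$. The \emph{running coupling} $v(r)$ is the probability that $W$ and $W'$ have visits in $B_r$ that are joined through loops contained in $B_r$. Along an initial family, for each fixed $A$ and uniformly in $s_1\le r\le As_1$,
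\begin{equation}\label{initial}
 \Pp(\text{two strands, among $W$, $W'$ and the loops in $B_r$, are linked in $B_r$})\longrightarrow0 .
\end{equation}
For (SO) and (ST) this is a first-moment bound. For (NN) it follows from the invariance principle, since independent Brownian paths in $\R^4$ are disjoint~\cite{DEK}.

\subsection{Small coupling}

Put $I=b^2\int_{|x|<1}|x-3\kappa e_1|^{-2}|x+3\kappa e_1|^{-2}\,dx$, the integral being over $\R^4$.

\begin{lemma}\label{pert}
Consider a model at scale $s$, and put $g=\int J$. Assume that $J\le Cgs^{-4}$, or that $J=\one_{\{0\}}$ and $s=s_0$. Let $r\ge s$ and $\Lambda=\log(2r/s)$. Then
\begin{align}
 v(r)&\ge cg/(1+g\Lambda) &&\text{if }r\ge2s,\label{lower}\\
 v(r)&=Ig\bigl(1+O(g\Lambda+s/r)\bigr)&&\text{if }g\Lambda\le c .\label{first}
\end{align}
The bound \eqref{lower} uses only direct links. In $\M(s,g)$, if $g\Lambda^2\le c$ and $s/r\le g$, then
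\begin{equation}\label{secondorder}
 I/v(r)=1/g-b(\alpha-2)\Lambda+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_j$ count the chains from $W$ to $W'$ through exactly $j$ loops, once for each choice of links. The walks have densities of visits $u,u'\asymp r^{-2}$ on $B_r$, and $\E Z_0=Ig(1+O(s/r))$. Two visits of $W$ at $x\ne y$ have density $(u(x)+u(y))G(x-y)$.

If a loop has diameter greater than $s/2$, then one of the arcs between a bounded number of its visits has diameter at least $cs$. The Green function of such arcs is at most $C(s+|x-y|)^{-2}$. The two-visit density of the soup therefore integrates to at most $C\Lambda$ in one variable. It follows that
\[
 \E\tbinom{Z_0}2\le Cg^2\Lambda,\qquad \E Z_j\le Cg(Cg\Lambda)^j .
\]
The second-moment method gives \eqref{lower}, and the Bonferroni inequalities give \eqref{first}.

In the standard model, two visits of the soup at distance greater than $s$ have density $\alpha G_{B_r}(x,y)^2$. Since $G_{B_r}(x,y)=G(x-y)+O(\dist(x,\partial B_r)^{-2})$, equation~\eqref{green} gives
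\[
 \E\tbinom{Z_0}2=2Ibg^2\Lambda+O(g^2),\qquad \E Z_1=\alpha Ibg^2\Lambda+O(g^2).
\]
By the Bonferroni inequalities, $v(r)$ differs from $\E Z_0-\E\binom{Z_0}2+\E Z_1$ by at most the expectation of
\[
 \tbinom{Z_0}3+Z_0Z_1+\tbinom{Z_1}2+\textstyle\sum_{j\ge2}Z_j .
\]
The first three terms count configurations of $n=3$ or $n=4$ links. Fix the order of the visits along each strand, and average the two ends of each link on the scale $s$. Each term is then bounded by $Cg^nr^{-4}\int_{B_{2r}^n}\prod_e(s+|z_e|)^{-2}$. Here $z_e$ is the displacement along an edge of a graph on the links, made of a path for each walk and a cycle for each loop.

For $n=3$ this graph is a doubled path or a triangle with one doubled edge. For $n=4$ it is the complete graph or a four-cycle with two opposite edges doubled. Each is a union of two edge-disjoint spanning trees, so $2xy\le x^2+y^2$ bounds the term by $Cg^n\Lambda^{n-1}$. Thus
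\[
 v(r)=Ig\bigl(1+b(\alpha-2)g\Lambda+O(g+g^2\Lambda^2+s/r)\bigr),
\]
which gives \eqref{secondorder}.
\end{proof}

\subsection{Weak models}

Fix a radius $r\ge100s$. The loops contained in $B_{2r}$ are called \emph{inner}. A visit is inner if it lies on an inner loop or on an $r$-window, the exit point excepted. A link is inner if at least one of its ends is. Everything else is \emph{outer}.

The \emph{terminals} are the $r$-windows and the outer visits in $B_{3r}$. The \emph{datum} $\omega$ lists the endpoints of the $k$ windows and the positions of the other terminals. The \emph{outcome} is the partition of the terminals generated by inner links and inner loops. Given the outer configuration, the inner one has a law $\Pp^\omega$ that depends only on $\omega$. This uses that $w=\alpha$ on every loop having a window.

\begin{lemma}\label{compare}
The following hold in any model at scale $s$, for windows with arbitrary endpoints.
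\begin{enumerate}
\item[(a)] Let $t\ge s$. Two independent $\kappa t$-windows have visits in $B_t$ that are joined through loops in $B_t$ with probability at least $cv(t)$.
\item[(b)] Let $\kappa t\le\rho\le r$ and $y,y'\in B_r$. Two independent $\rho$-windows centered at $y,y'$ have visits in $B(y,t)$ and $B(y',t)$ that are joined through loops in $B_{2r}$ with probability at most $C(r/\rho)^4v(2r)$.
\item[(c)] Let $s\le t\le r$. The probability that two distinct loops of diameter greater than $t$ have visits in $B_r$ joined through loops in $B_r$ is at most $C(r/t)^{12}v(2r)$. Under $\Pp^\omega$ at a radius at least $2r$, with the windows counted among these loops, the bound holds with an extra factor $(1+k)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), a connection of $W$ and $W'$ uses one window of each. The expected number of windows is bounded, and by Lemma~\ref{window} their passage laws are comparable to those of the given windows.

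For (b), the two walks defining $v(2r)$ have $\rho$-windows at $y$ and $y'$ with probability at least $c(\rho/r)^4$. Compare the passage laws again.

For (c), cover $B_r$ by $C(r/t)^4$ balls of radius $t/(5\kappa)$. A strand of diameter greater than $t$ visits such a ball only during concentric $t/5$-windows. The expected number of these windows is at most $C(1+k)$ per center. By the Mecke formula, the two strands are independent and the remaining loops form a fresh soup. Now apply (b).
\end{proof}

A model is \emph{$\epsilon$-weak up to $R$} if $v(r)\le\epsilon$ for $s\le r<R$, and if the probability that two distinct loops contained in $B_{1300s}$ are linked is at most $\epsilon$.

\begin{lemma}\label{tail}
Let $\tau(t)$ be the probability that a chain of loops of diameter at most $t$ meets both $B_t$ and $B_{10t}^c$. If the model is $\epsilon$-weak up to $R$ and $\epsilon\le c$, then $\tau(t)\le C\epsilon$ for $s\le t\le R/30$.
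\end{lemma}

\begin{proof}
A minimal such chain lies in $B_{13t}$ and has at least two members. This proves the bound for $t\le100s$.

Next consider a minimal chain for $\tau(100t)$. By Lemma~\ref{compare}(c), the probability that it can contain two loops of diameter greater than $t$ is at most $C\epsilon$. Otherwise it contains a subchain of diameter at least $300t$ made of loops of diameter at most $t$. That subchain realizes two translates of the event defining $\tau(t)$, at centers more than $30t$ apart in a fixed net of bounded size. These two events are independent. Hence $\tau(100t)\le C\tau(t)^2+C\epsilon$, and the claim follows by induction.
\end{proof}

\section{Local perturbations seen from a distance}\label{sec:sources}

\subsection{Sources and their charge}

A \emph{source at radius $r$} assigns to each datum $\omega$ a signed measure $\nu^\omega$ of total mass zero on the partitions of the terminals, compatibly with relabeling. It describes a first-order change of the law of the outcome. Its norm is
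\[
 \|\nu\|=\sup_\omega\ (1+k)^{-3}\sum_{\cP}|\nu^\omega(\cP)| .
\]

For $r'\ge10r$ we define a source $\nu_{\to r'}$ at radius $r'$. Sample the inner configuration at radius $r'$, which determines the datum $\omega$ at radius $r$. Replace the inner loops and inner links at radius $r$ by the connections prescribed by a partition $\cP$, and read off the outcome at radius $r'$. Finally integrate $\cP$ against $\nu^\omega$ and take the expectation. By the tower property, these transports compose, and they do not change the effect of the source on any function of the outer configuration and the outcome at radius $r'$.

Let $K$ be large and put
\[
 \rho=Kr,\qquad r'=10\rho,\qquad T\nu=(r'/r)^4\,\nu_{\to r'} .
\]
The factor $(r'/r)^4$ is the ratio of volumes.

Given a configuration and a partition $\cP$ of the terminals at radius $r$, define a partition $\hat\cP$ of the $\rho$-windows. Two of them are related if they are connected using only $\cP$, those outer links at radius $r$ that have both ends in $B_{4r}$, and $\rho$-windows and loops in $B_{2\rho}$ as intermediate vertices. Both $\hat\cP$ and the datum at radius $r$ depend on the $\rho$-windows only through their passages through $B_{4r}$.

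The \emph{reference law} is the inner law at radius $\rho$ with exactly two windows, having fixed endpoints and conditioned to visit $B_{4r}$. The \emph{charge} of $\nu$ is
\[
 Q_r(\nu)=\E^{\rm ref}\sum_{\cP}\nu^\omega(\cP)\,\one\{\hat\cP\text{ relates the two windows}\}.
\]
The indicator is increasing under coarsening of $\cP$. If $\cP$ is the true outcome, Lemma~\ref{compare}(b) gives
\begin{equation}\label{apart}
 \Pp^{\rm ref}(\hat\cP\text{ relates the two windows})\le CK^4v(2\rho).
\end{equation}

\subsection{Only the charge survives}

\begin{proposition}\label{rank}
For every large $K$ there is $\epsilon(K)>0$ with the following property. If the model is $\epsilon(K)$-weak up to $r'$, there is a source $\zeta$ at radius $r'$ such that, for every source $\nu$ at radius $r$,
\[
 \|T\nu-Q_r(\nu)\zeta\|\le CK^{-1/2}\|\nu\|,\qquad |Q_r(\nu)|\le C\|\nu\|,\qquad\|\zeta\|\le C .
\]
If it is $\epsilon(K)$-weak up to $10Kr'$, then also $Q_{r'}(\zeta)\ge c$.
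\end{proposition}

\paragraph{Proof idea.}
In a weak model, large loops near the source are rarely connected to each other. The source can then act at a distance only by connecting strands that pass through it and travel far. One such strand gives no effect. Three have probability of order $K^{-6}$, which beats the volume factor $K^4$. Two have probability of order $K^{-4}$, and near the source they have forgotten their endpoints.

\begin{proof}
\emph{Step 1: removing the connections away from the source.}
Work under $\Pp^{\omega'}$ at radius $r'$, with $k$ windows. Call an inner loop \emph{small} if its diameter is at most $r/100$. Call the other inner loops and the $r'$-windows \emph{large}. Let $\mathcal G$ be the event that both of the following hold:
\begin{enumerate}
\item[(G1)] every chain of small loops meeting $B_{3\rho}$ has diameter at most $r/2$;
\item[(G2)] no two distinct large strands have visits in $B_{4\rho}$ joined through loops in $B_{4\rho}$.
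\end{enumerate}
In an $\epsilon$-weak model, Lemmas~\ref{tail} and~\ref{compare}(c) give $\Pp^{\omega'}(\mathcal G^c)\le C_K\epsilon(1+k)^2$. For $\epsilon\le\epsilon(K)$ it follows that
\begin{equation}\label{bad}
 \E^{\omega'}\bigl[(1+k_r)^3;\mathcal G^c\bigr]\le CK^{-6}(1+k)^3 .
\end{equation}
For $k\ge K^2$ this is just \eqref{moments}. For $k\le K^2$ use \eqref{moments} and Cauchy--Schwarz.

We claim that on $\mathcal G$, for every $\cP$, substituting $\cP$ at radius $r$ and substituting $\hat\cP$ at radius $\rho$ give the same outcome at radius $r'$. Here $\hat\cP$ leaves the terminals that are not windows isolated. Every connection in the second configuration is present in the first.

Conversely, take a simple path between two $r'$-terminals in the first configuration. Cut it at the large strands and at the terminals, so that only small loops lie inside each piece. There are three kinds of piece.
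\begin{itemize}
\item A piece that uses only outer links at radius $\rho$ is present in the second configuration.
\item A piece that uses $\cP$ has all its links in $B_{4r}$, by (G1). It therefore ends on two large strands.
\item A piece that uses an inner link at radius $\rho$, but not $\cP$, stays in $B_{4\rho}$ by (G1). It would join two distinct large strands in the original configuration, which (G2) excludes.
\end{itemize}
A large loop contained in $B_{2\rho}$ can be adjacent only to pieces of the second kind. These pieces therefore concatenate to connections between $\rho$-windows, which are recorded in $\hat\cP$. This proves the claim.

Define a source at radius $\rho$ by $\hat\nu^{\,\omega_\rho}=\E^{\omega_\rho}\sum_\cP\nu^\omega(\cP)\delta_{\hat\cP}$. The claim and \eqref{bad} give
\begin{equation}\label{step1}
 \|\nu_{\to r'}-\hat\nu_{\to r'}\|\le CK^{-6}\|\nu\| .
\end{equation}

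\emph{Step 2: counting the passing strands.}
Now work under $\Pp^{\omega_\rho}$, with $k$ windows. Let $\mathcal V$ be the set of those that visit $B_{4r}$. Window $i$ belongs to $\mathcal V$ with probability $p_i\asymp K^{-2}$, independently of the others.

If $|\mathcal V|\le1$, then $\hat\cP$ is the partition into singletons for every $\cP$. This case contributes nothing, because $\nu^\omega$ has mass zero. The case $|\mathcal V|\ge3$ contributes at most
\[
 C\|\nu\|\,\E\bigl[|\mathcal V|^3;|\mathcal V|\ge3\bigr]\le C\|\nu\|k^3K^{-6}.
\]

The event $\mathcal V=\{i,j\}$ has probability $p_ip_j(1+O(kK^{-2}))$. Given this event, Lemma~\ref{window} shows that the two passages have their reference law up to a density $1+O(K^{-1/2})$. The conditional contribution is therefore $(Q_r(\nu)+O(K^{-1/2}\|\nu\|))(\delta_{ij}-\delta_\circ)$. Here $\delta_\circ$ is the point mass at the partition into singletons, and $\delta_{ij}$ at the partition that merges only $i$ and $j$. Also $|Q_r(\nu)|\le C\|\nu\|$ by the moment bound.

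Put $\hat\zeta=\sum_{i<j}p_ip_j(\delta_{ij}-\delta_\circ)$. We have shown that
\[
 \|\hat\nu-Q_r(\nu)\hat\zeta\|\le CK^{-9/2}\|\nu\|,\qquad\|\hat\zeta\|\le CK^{-4}.
\]
By \eqref{moments}, transport from $\rho$ to $10\rho$ has bounded norm. Together with \eqref{step1}, this proves the three inequalities for $\zeta=(r'/r)^4\hat\zeta_{\to r'}$.

\emph{Step 3: the charge of $\zeta$.}
Every term of $\hat\zeta$ contributes a nonnegative amount to $Q_{r'}(\zeta)$. Under the reference law at radius $r'$, both reference windows visit $B_\rho=B_{r'/10}$ with probability at least $c$. By \eqref{apart}, for small $\epsilon(K)$ they do so and are unrelated with probability at least $c/2$. On that event, a term that merges one $\rho$-window of each contributes $(r'/r)^4p_ip_j\ge c$.
\end{proof}

\begin{lemma}\label{arm}
Let $K$ be large, and let the model be $\epsilon(K)$-weak up to $R$. For $100s\le u\le R$, the probability that a chain meets both $B_u$ and $B_R^c$ is at most $C_K(u/R)^{19/10}$. This remains true if two independent walks started outside $B_R$ are added.
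\end{lemma}

\begin{proof}
For $r\ge u$, let $h_r(\omega)$ be the $\Pp^\omega$-probability that some visit to $B_u$ lies on a window or is connected to a terminal. Put $H_r=\sup_\omega h_r(\omega)(1+k)^{-3}$, so that $H_u\le1$.

The event for $r'$ implies the event for $r$. It also implies that an $r$-terminal lies on, or is connected by outer links at radius $r$ to, an $r'$-terminal. This second event is determined by the outer configuration at radius $r$. On $\mathcal G$ it forces $\mathcal V\ne\varnothing$. Indeed, by (G1) the connection reaches a large strand within $B_{4r}$, and by (G1) and (G2) that strand cannot be contained in $B_{2\rho}$. Hence, by \eqref{bad} and \eqref{moments},
\[
 h_{r'}(\omega')\le H_r\,\E^{\omega'}\bigl[(1+k_r)^3(\one_{\mathcal G^c}+\one_{\mathcal V\ne\varnothing})\bigr]\le CK^{-2}H_r(1+k)^3 .
\]
For large $K$ we get $H_{r'}\le(10K)^{-19/10}H_r$. Iterate up to the last radius below $R/3$, where the number of windows has bounded moments.
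\end{proof}

\section{Moving the cutoff}\label{sec:cutoff}

We use two kinds of \emph{observable}, both bounded by one in absolute value.

For the first kind, fix a smooth domain $D$ and finitely many balls $U_i$. Keep only the loops contained in $D$, and label each by the set of balls it meets. A loop is \emph{big} if it meets two balls at positive distance from each other. An observable $f$ is a function of the labeled big loops and of their partition into clusters. Put $\Sigma=\partial D\cup\bigcup_i\partial U_i$. A length $\ell$ is \emph{admissible} if it is at most every positive distance between two of the balls.

The second kind is the indicator defining $v(r)$. Here $D=B_r$, $\Sigma=\partial B_r$, the big strands are $W$ and $W'$, and every $\ell\le r$ is admissible.

For both kinds we define the scale-invariant quantity
\[
 M(f,\ell)=\ell^{-4}\int_{\{x\in\R^4:\ \dist(x,D)<\ell\}}\Bigl(\frac{\ell}{\min\{\ell,\dist(x,\Sigma)\}}\Bigr)^{3/4}dx<\infty .
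\]
For $v(r)$ it is at most $C(r/\ell)^4$.

\begin{proposition}\label{cutoff}
Let $\epsilon_0$ be small and $A=C\epsilon_0^{-4}$, with a suitable constant $C$. Consider a sufficiently late member of an initial family, and suppose that $v\le\epsilon_0$ on $[s_1,R)$. For every $s\in[s_1,R/A)$ there is $g\in[0,C\epsilon_0]$ such that
\begin{equation}\label{replace}
 \bigl|\E f-\E_{\M(s,g)}f\bigr|\le CM(f,\ell)\,(s/\ell)^{1/4}
\end{equation}
for every observable $f$ and every admissible $\ell\in[As,R]$.
\end{proposition}

The proof removes small loops and old links continuously. New links are added at the rate that cancels the charge of this removal. What remains contracts by Proposition~\ref{rank}.

\begin{proof}
We first pass to a standard model at scale $s_1$. We then double the scale repeatedly, with a smaller ratio in the last stage if necessary. Consider one stage, and write $s$ for its target scale.

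For $\theta\in[0,1]$, multiply the weight of the loops of diameter at most $s$ by $1-\theta$, and keep each old link with probability $1-\theta$. Add an independent layer of links with link function $\gamma\phi_s$. This is a model at scale $s$. It is the old model at $(\theta,\gamma)=(0,0)$, and it is $\M(s,\gamma)$ at $\theta=1$. In Steps 1--3 we assume that it is $\epsilon(K)$-weak up to $R$. Step 4 verifies this assumption.

\emph{Step 1: the two sources.}
By the Russo and Mecke formulas, $\partial_\theta\E f$ and $\partial_\gamma\E f$ are weighted sums of the changes in $f$ caused by one link or one loop. Locate each link and each loop at its lexicographically smallest point. The terms located in $B_s$ define sources $\nu^-$ and $\nu^+$ at radius $r_0=100s$, for the two derivatives respectively. The full derivatives are obtained by translating these terms by $x$, integrating over $x$, and dividing by the volume of $B_s$.

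A link within one window or one inner loop does not affect the outcome. Under $\Pp^\omega$, the density of visits on $B_{2s}$ is at most $C(1+k)s^{-2}$. The links between different windows or loops thus have expected total weight at most $C(1+k)^2$. The removed loops have mass at most $C$. Hence $\|\nu^\pm\|\le C$.

Under the reference law, let $Y$ be the sum of $\phi_s$ over the pairs of visits, one from each reference window, that are located in $B_s$. By Lemma~\ref{window}, $\E Y\ge c$ and $\E Y^2\le C$. If the two windows are unrelated, each such link relates them. Thus \eqref{apart} and Cauchy--Schwarz give $Q_{r_0}(\nu^+)\ge c$.

\emph{Step 2: the compensating rate.}
Put $r_j=(10K)^jr_0$, and let $m$ be the largest integer with $r_{m+1}\le R$. Let $C_0\ge1$ bound all of $\|Q\|$, $\|\zeta\|$, $1/Q(\zeta)$, $\|\nu^+\|$ and $1/Q(\nu^+)$. It does not depend on $K$. Let $\eta=CK^{-1/2}$ be the error in Proposition~\ref{rank}, and call a source \emph{charged} if $|Q(\nu)|>2C_0^2\eta\|\nu\|$.

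If $\nu$ is charged, then $T\nu=Q(\nu)(\zeta+e)$ with $\|e\|\le1/(2C_0^2)$. Hence $|Q(T\nu)|\ge\|T\nu\|/(4C_0^2)>0$. If $\nu$ is not charged, then $\|T\nu\|\le3C_0^3\eta\|\nu\|$. We now fix $K$ so large that Lemma~\ref{arm} applies, that $\nu^+$ is charged, that $T$ preserves charged sources, and that $3C_0^3\eta\le(10K)^{-1/4}$. From here on, constants may depend on $K$.

Since $T^m\nu^+$ is charged, we may define
\[
 \beta(\theta,\gamma)=-\frac{Q_{r_m}(T^m\nu^-)}{Q_{r_m}(T^m\nu^+)},\qquad \nu=\nu^-+\beta\nu^+ .
\]
The function $\beta$ is continuous. It is nonnegative, because the charge is the response of an increasing event, $\nu^-$ removes connections, and $\nu^+$ adds them.

The source $T^m\nu$ has charge zero, so none of $\nu,T\nu,\dots,T^m\nu$ is charged. For $\nu$ itself this gives $\beta\le C$. For the iterates it gives
\begin{equation}\label{decay}
 \|\nu_{\to r_j}\|\le C(s/r_j)^{17/4},\qquad 0\le j\le m .
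\end{equation}
Let $\gamma(\theta)$ be a solution of $\gamma'=\beta(\theta,\gamma)$ with $\gamma(0)=0$, which exists by Peano's theorem.

\emph{Step 3: the effect on an observable.}
Consider the terms of $\frac d{d\theta}\E f$ located in $B(x,s)$, and put $d(x)=\max\{s,\min\{\ell,\dist(x,\Sigma)\}\}$. Suppose first that $x\in D$ and $d(x)\ge4r_0$. Choose the largest $j\le m$ with $4r_j\le d(x)$, so that $r_j\asymp d(x)$.

The ball $B(x,3r_j)$ does not meet $\Sigma$. Hence labels and containment in $D$ are determined by the outer configuration at radius $r_j$ around $x$. No inner loop is big, and the inner law is $\Pp^\omega$. The terms in question are therefore the response of $f$ to $\nu_{\to r_j}$.

This response vanishes unless $f$ depends on the outcome. That requires two distinct clusters of outer links, each carrying a terminal and containing a big strand. In the unrestricted configuration it implies the event $\mathcal T$ that two disjoint chains of outer links lead from terminals to distance $\ell/2$ from $x$.

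By the BK inequality~\cite{BK} and Lemma~\ref{arm}, $\Pp(\mathcal T)\le C(r_j/\ell)^{19/5}$. To apply BK, approximate the Poisson counts by Bernoulli variables, as in \cite[Section~6.1]{Vog}, and treat the links as further Bernoulli variables. If $W,W'$ are present, condition on them and sum over the ways of assigning them to the two chains. H\"older's inequality then gives $\E[(1+k_{r_j})^3;\mathcal T]\le C(r_j/\ell)^{7/2}$. By \eqref{decay}, the terms located in $B(x,s)$ sum to at most
\begin{equation}\label{local}
 C\,(s/d(x))^{17/4}\,(d(x)/\ell)^{7/2}
\end{equation}
in absolute value.

If $d(x)<4r_0$, we use no cancellation. Given the unrestricted outer configuration at radius $r_0$, the terms that can affect $f$ have expected total weight at most $C(1+k_{r_0})^2$, and they vanish off $\mathcal T$. This gives \eqref{local} again. Points farther than $s$ from $D$ contribute nothing.

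Integrating \eqref{local} over $x$ and dividing by the volume of $B_s$, we obtain
\[
 \Bigl|\frac d{d\theta}\E f\Bigr|\le CM(f,\ell)(s/\ell)^{1/4}.
\]
The sum over the stages is geometric, and gives \eqref{replace}.

\emph{Step 4: the model stays weak.}
Put $g_*=4\epsilon_0/I$. We claim that, in every stage and at every time,
\begin{equation}\label{boot}
 \gamma<g_*\quad\text{and}\quad v(r)<2\epsilon_0\ \text{ for }As\le r<R .
\end{equation}
Suppose that this holds, with non-strict inequalities, up to the present time. Since $g_*\log A$ is small, \eqref{first} gives $v(r)\le C\epsilon_0$ for $s\le r\le As$. In the first stage, apply \eqref{first} to the new links and \eqref{initial} to the old ones. A first-moment bound, again with \eqref{initial} in the first stage, controls the links in $B_{1300s}$. The model is thus $C\epsilon_0$-weak, and Steps 1--3 apply once $C\epsilon_0<\epsilon(K)$.

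Taking $\ell=r$ in Step 3 gives $v(r)\le\epsilon_0+CA^{-1/4}$ for $As\le r<R$. We choose $A$ so that this is at most $3\epsilon_0/2$. The present model contains $\M(s,\gamma)$, so \eqref{first} gives $\gamma\le2v(As)/I\le3\epsilon_0/I$. Both inequalities in \eqref{boot} are therefore strict, and by continuity they persist to the end.
\end{proof}

\section{The flow of the coupling}\label{sec:flow}

Fix $\alpha\ne2$ and a small $\epsilon_0$. For a member of an initial family, define
\[
 \xi=\inf\{r\ge s_1:v(r)>\epsilon_0\}.
\]
By \eqref{initial}, $\xi/s_1\to\infty$. We always consider sufficiently late members.

\begin{lemma}\label{recursion}
Let $r\le R\le\xi$ with $R<\infty$, and let $\varepsilon\le\epsilon_0$ satisfy $\varepsilon^{20}r\ge s_1$. Put $\mathcal I=[\varepsilon r,r/\varepsilon]\cap(0,2R]$. Suppose that $v\le2\varepsilon$ at some point of $\mathcal I$, and that $v\ge\varepsilon/2$ at some point of $\mathcal I$. Then
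\[
 I/v(t)+b(\alpha-2)\log t
\]
varies by at most $C$ on $\mathcal I$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{cutoff} with $s=\varepsilon^{20}r$. On $\mathcal I$, the running couplings of the model and of $\M(s,g)$ differ by at most $C\varepsilon^4$. By \eqref{first} and monotonicity in $g$, the two hypotheses on $v$ give $g\asymp\varepsilon$. Since $\log(2t/s)\le22\log(1/\varepsilon)$ on $\mathcal I$, equation~\eqref{secondorder} applies there.
\end{proof}

\begin{proposition}\label{running}
If $\alpha<2$, then $\xi=\infty$. If $\alpha>2$, then $\xi<\infty$ and
\begin{equation}\label{af}
 I/v(t)=(1+o(1))\,b(\alpha-2)\log(\xi/t)\qquad\text{as }\xi/t\to\infty,
\end{equation}
uniformly in $t\ge t_*:=s_1\log^{21}(\xi/s_1)$. For \textup{(SO)} and \textup{(ST)}, moreover,
\begin{equation}\label{length}
 \log(\xi/s_1)\sim\frac1{b(\alpha-2)g_1}.
\end{equation}
\end{proposition}

\begin{proof}
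Take $\epsilon_0$ so small that $b|\alpha-2|\log(1/\epsilon_0)$ exceeds the constant in Lemma~\ref{recursion} by at least one.

Let $\alpha<2$ and suppose that $\xi<\infty$. The lemma with $r=R=\xi$ and $\varepsilon=\epsilon_0$ gives $v(\epsilon_0\xi)>\epsilon_0$. This contradicts the definition of $\xi$.

Let $\alpha>2$ and suppose that $\xi=\infty$. Direct links and \eqref{lower} give $v(r)\ge c'/\log r$ for large $r$, with $c'$ depending on the model. So the lemma applies at every large $r$ with $\varepsilon=v(r)$. It shows that $I/v$ decreases by at least one from $r$ to $r/v(r)$. This cannot continue forever, so $\xi<\infty$.

Now apply the lemma at $r=\xi$, and then repeatedly replace $r$ by $\varepsilon r$, taking $\varepsilon=v(r)$ after the first step. Each step increases $I/v$ by $b(\alpha-2)\log(1/\varepsilon)+O(1)$. Throughout, $\varepsilon\ge c/\log(\xi/s_1)$, so the lemma remains applicable down to $t_*$. As $\varepsilon\to0$ along these steps, we obtain \eqref{af}.

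For (SO) and (ST), comparing \eqref{af} with \eqref{lower} at $t_*$ gives $\log(\xi/s_1)\le C/g_1$. Thus $g_1\log(t_*/s_1)\to0$, and \eqref{first} gives $v(t_*)\sim Ig_1$. Together with \eqref{af}, this is \eqref{length}.
\end{proof}

\section{The continuum limit}\label{sec:limit}

In the first three subsections, $\alpha>2$.

\subsection{Subsequential limits}

Let $\mathsf B_{s,g}$ be the Brownian version of the standard model. It consists of the Brownian loops of diameter greater than $s$. Two paths $\ell,\ell'$ are linked according to a Poisson process with intensity $g|B_s|^{-1}\one\{|\ell(t)-\ell'(t')|\le s\}\,dt\,dt'$.

A bounded domain contains finitely many of these loops. By the invariance principle, $\M(s\xi,g)$ rescaled by $\xi$ converges to $\mathsf B_{s,g}$ on every observable, for fixed $s$. This also holds when $g$ and a dilation of the observable vary along convergent sequences.

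Rescale an initial family by $\xi$. Pass to a subsequence along which the couplings given by Proposition~\ref{cutoff} converge for a sequence of cutoffs $s\xi$ with $s\downarrow0$. By \eqref{replace}, $\E f$ then converges to a number $\Pi(f)$ for every observable $f$. Passing to a further subsequence does not change $\Pi$. Hence, for \emph{every} small $s$, there is $g$ such that
\begin{equation}\label{approx}
 |\Pi(f)-\mathsf B_{s,g}(f)|\le C_fs^{1/4}\qquad\text{for all $f$, once $s\le c_f$}.
\end{equation}
The constants are uniform over bounded dilations of $f$, and invariant under isometries.

For $\lambda>0$, let $\Pi^\lambda$ be the limit obtained by rescaling by $\lambda\xi$. Its running coupling is $v_{\Pi^\lambda}(r)=v_\Pi(\lambda r)$. Since $\mathsf B_{s,g}(f)$ is continuous under dilation of $f$, \eqref{approx} shows that $\lambda\mapsto\Pi^\lambda(f)$ is continuous. By the definition of $\xi$ and by \eqref{af},
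\begin{equation}\label{vlimit}
 v_\Pi\le\epsilon_0\text{ on }(0,1],\qquad v_\Pi(1)=\epsilon_0,\qquad
 v_\Pi(r)\sim\frac{I}{b(\alpha-2)\log(1/r)}\quad(r\downarrow0).
\end{equation}

\subsection{Uniqueness}

Let $\mathcal S$ consist of all these limits and their dilates, for all initial families at intensity $\alpha$ and all small $\epsilon_0$. Each member satisfies \eqref{approx}. Write $\Pi\preceq\Pi'$ if $\Pi(f)\le\Pi'(f)$ for every observable that increases under coarsening of the partition. Such observables determine all the others, so this is a partial order.

The order is total. Indeed, approximate $\Pi$ and $\Pi'$ by $\mathsf B_{s,g}$ and $\mathsf B_{s,g'}$. One of the inequalities $g\le g'$, $g'\le g$ holds along a sequence $s\to0$, and $\mathsf B_{s,g}$ is increasing in $g$.

Next, any two members are dilates of one another. By \eqref{vlimit} we may dilate them so that $0<v_{\Pi'}(1)<v_\Pi(1)$. Then $\Pi'\preceq\Pi^1$, while $\Pi^\lambda\preceq\Pi'$ for small $\lambda$. The sets $\{\lambda:\Pi^\lambda\preceq\Pi'\}$ and $\{\lambda:\Pi'\preceq\Pi^\lambda\}$ are closed, nonempty, and cover $(0,\infty)$. They must intersect, so $\Pi'=\Pi^\lambda$ for some $\lambda$.

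It remains to fix the dilation. Choose one $\Pi\in\mathcal S$. For all but countably many small $\epsilon_0$,
\[
 \inf\{r:v_\Pi(r)\ge\epsilon_0\}=\inf\{r:v_\Pi(r)>\epsilon_0\}.
\]
Define $\xi$ with such an $\epsilon_0$. Every subsequential limit is some $\Pi^\lambda$, and the first two statements of \eqref{vlimit} force $\lambda$ to be this common value. All initial families therefore converge, on every observable, to one limit. We call it $\Pi$ from now on.

\subsection{Proof of Theorem~\ref{main}(i)--(iii)}

For each $\delta>0$, the loops of diameter greater than $\delta$ in $D$ converge to those of the Brownian soup. They are finite in number, so they are tight jointly with their partition. Almost surely no Brownian loop touches a given ball without entering it. The labels and the partition of the big loops therefore pass to any subsequential limit. As the balls exhaust a countable base, these data determine the loops and their partition. Thus the pictures converge.

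Part (i) follows from \eqref{approx}, because $\mathsf B_{s,g}$ is invariant under isometries.

For (ii), Lemma~\ref{compare}(c) bounds the probability from above by $Cv_\Pi(2r)$. Conversely, with probability at least $c$, two loops contained in $B_r$ have $r/3$-windows. Lemma~\ref{compare}(a) then gives the lower bound $cv_\Pi(r/(3\kappa))$. Now apply \eqref{vlimit}. Invariance under a dilation would make the probability periodic in $\log r$, which is impossible.

Part (iii) is \eqref{length}, with $1/g_1=\sigma^4\sim L^4/9$ and $\xi_L=\sigma\xi$. \qed

\subsection{Percolation at large intensity}

The threshold $\epsilon_0$ depends on $\alpha$. We first need a lower bound on the coupling that does not. Write $\Pi(\alpha)$ for the limit at intensity $\alpha$, and put $V(\alpha)=\sup_rv_{\Pi(\alpha)}(r)>0$.

\begin{lemma}\label{monotone}
The function $V$ is nondecreasing on $(2,\infty)$.
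\end{lemma}

\begin{proof}
It suffices to compare $\alpha'<\alpha$ with $(\alpha-2)/(\alpha'-2)<21/20$. For small $\delta$, take a member of (SO) at intensity $\alpha$ so late that $|v(r\xi)-v_{\Pi(\alpha)}(r)|\le\delta$ for $\delta\le r\le1/\delta$, and that $t_*\le\delta\xi$. Let $\M(\delta\xi,g)$ be given by Proposition~\ref{cutoff}. Comparing \eqref{af} and \eqref{first} at $t=\delta\xi\log^{20}(1/\delta)$, where the error in \eqref{replace} is $O(\log^{-5}(1/\delta))$, gives
\[
 1/g\sim b(\alpha-2)\log(1/\delta)\qquad(\delta\to0).
\]

Lower the intensity of this standard model to $\alpha'$, keeping its links. As $\delta\to0$ we obtain a family of type (ST), which converges to $\Pi(\alpha')$ at its own length $\xi'$. By \eqref{length}, $\xi'/\xi\to\infty$ and $\xi'/\xi\le\delta^{-1/20}$ for small $\delta$.

Fix $r>0$. At radius $r\xi'$, the error in \eqref{replace} is at most $C(r\xi'/\xi)^4\delta^{1/4}\le Cr^4\delta^{1/20}$. Lowering the intensity can only lower $v$. Hence $V(\alpha)\ge v_{\Pi(\alpha')}(r)-o(1)$. Let $\delta\to0$ and take the supremum over $r$.
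\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iv)]
Let $\alpha\ge3$. By Lemma~\ref{monotone}, there is a fixed multiple $t$ of $\xi$ such that $v(t)\ge V(3)/2$ for all late members of either family. Put $\rho=\kappa t$. Take a planar square grid of mesh $10n\rho$, and place $n$ disjoint balls of radius $2\rho$ along the middle half of each edge.

For a vertex $z$, let $\mathcal A_z$ be the set of loops that stay within two meshes of $z$ and have $\rho$-windows in precisely the $4n$ balls on the edges at $z$. These sets are disjoint, and membership is determined by the arcs outside the windows. By the invariance principle, $\mu(\mathcal A_z)\ge c(n)>0$.

Choose a loop of the soup uniformly in each $\mathcal A_z$ that contains one. Call an edge open if the loops at its two ends exist and are joined through the loops in one of its $n$ balls. Given the outer arcs, the trials in different balls are independent. By Lemma~\ref{compare}(a), whose constant does not depend on $\alpha$, an edge is open with probability at least
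\[
 \bigl(1-2e^{-\alpha c(n)}\bigr)\bigl(1-(1-cV(3))^n\bigr).
\]
Edges without a common vertex are independent. Choose first $n$ and then $\alpha_1$ so large that the open edges dominate a supercritical Bernoulli percolation~\cite{LSS}.

For $\alpha\ge\alpha_1$ the lattice models then percolate. With probability bounded below, an infinite open path starts at the origin of the grid. Its initial part gives, for every large $R$, a cluster of loops in $B_{R\xi}$ that contains a macroscopic loop near the origin and another outside $B_{2R\xi/3}$. This passes to the limit and proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
Let $\alpha<2$. Proposition~\ref{running} holds for every small $\epsilon_0$, so $\sup_{r\ge s_1}v(r)\to0$. By Lemma~\ref{compare}(c), the probability that two macroscopic loops in $D$ lie in one cluster tends to zero. This proves the first assertion.

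By \eqref{initial}, the late members are $\epsilon(K)$-weak up to every radius. Lemma~\ref{arm} shows that they do not percolate, so $\liminf\alpha_c\ge2$. The bound $\limsup\alpha_c\le\alpha_1$ was obtained in the preceding proof.
\end{proof}

\end{document}
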